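\documentclass[11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{cond}[thm]{Condition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\res}{res}
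\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\cInd}{c-Ind}

\begin{document}

\title{Ihara's lemma for $\GL_3$ over $\Q$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Ihara's lemma for $\GL_3$ over $\Q$. Specifically, for any primes $\ell\neq p$, every irreducible $\GL_3(\Q_\ell)$-submodule of the degree $2$ mod $p$ cohomology, localized at a non-Eisenstein maximal ideal, is generic. The level and weight are arbitrary, and there is no banality or large image hypothesis. We deduce that the degeneracy maps at $\ell$ are jointly injective, and we obtain a level-raising theorem that applies to torsion classes. The locally symmetric spaces here have no algebraic structure. Our method is to restrict modular symbols to $\GL_2$ and deform the restrictions by characters of $p$-power order.
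\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We prove Ihara's lemma for the mod $p$ cohomology of congruence subgroups of $\GL_3(\Q)$, at every non-Eisenstein maximal ideal and every prime $\ell\neq p$. As an application, we raise the level of mod $p$ eigenclasses, whether or not they lift to characteristic $0$.

\subsection{Context and relevance}
Congruences between automorphic forms of different levels are governed by the following expectation.

\medskip
\noindent\emph{In the lowest degree where non-Eisenstein mod $p$ cohomology occurs, every irreducible submodule for $\GL_n(\Q_\ell)$, $\ell\neq p$, is generic.}
\medskip

For modular curves, this is Ihara's lemma \cite{Ih}, on which Ribet's level-raising theorem rests \cite{Rib}. The non-generic irreducible representations of $\GL_2(\Q_\ell)$ are characters, so in that case one only has to understand the classes fixed by $\SL_2(\Q_\ell)$. For $n\geq3$, there are infinite-dimensional non-generic representations, and no such reduction is available. The results closest to ours are as follows.
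\begin{itemize}
\item $\GL_2$ and its inner forms: Diamond--Taylor and Manning--Shotton treat Shimura curves \cite{DT,MS}. Klosin and Calegari--Venkatesh treat Bianchi manifolds \cite{Kl,CV}, and the latter also raise the level of torsion classes.
\item Definite unitary groups: Here the expectation is a conjecture of Clozel--Harris--Taylor \cite[Conjecture B]{CHT}. Yang proves it for banal $p$ at certain unramified places where Frobenius has distinct eigenvalues, under a global genericity hypothesis \cite{Yang}. His proof uses the geometry of Shimura varieties.
\item $\GL_3$ over $\Q$: This case is settled by Theorem \ref{thm:main}.
\end{itemize}
The cohomology of congruence subgroups of $\SL_3(\Z)$ has been studied extensively by computer \cite{AGG,ADP}, but we know of no earlier form of Ihara's lemma for it.

Fix distinct primes $p$ and $\ell$, and put $k=\overline{\F}_p$. Let $K=\prod_rK_r\subset\GL_3(\widehat\Z)$ be a neat open subgroup, and let $X_K$ be the associated $5$-dimensional locally symmetric space. Let $V$ be a finite-dimensional smooth $k$-representation of $K_p$, viewed as a local system on $X_K$. Let $\Sigma$ be a finite set of primes containing $p$, $\ell$, and each $r$ with $K_r\neq\GL_3(\Z_r)$. Let $\fm$ be a maximal ideal, with residue field $k$, of the $k$-algebra of Hecke operators $T_{r,i}$, $r\notin\Sigma$. We write
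\[
P_r(X)=X^3-T_{r,1}X^2+rT_{r,2}X-r^3T_{r,3}.
\]

\begin{cond}\label{cond:nonEis}
There is a continuous \emph{irreducible} representation $\rho:\Gal(\overline\Q/\Q)\to\GL_3(k)$, unramified outside $\Sigma$, with $\det(X-\rho(\Frob_r))\equiv P_r(X)\bmod\fm$ for all $r\notin\Sigma$.
\end{cond}

Scholze has attached a semisimple $\rho$ to each $\fm$ that occurs in cohomology \cite{Sch}. So Condition \ref{cond:nonEis} says just that $\fm$ is non-Eisenstein. The localized cohomology then lies in degrees $2$ and $3$. Taking the limit over open subgroups $K'_\ell\subset K_\ell$, we obtain an admissible representation
\[
\cH=\varinjlim_{K'_\ell}H^2(X_{K^\ell K'_\ell},V)_\fm
\]
of $\GL_3(\Q_\ell)$.

\begin{thm}[Main theorem: Ihara's lemma for $\GL_3$]\label{thm:main}
If $\fm$ meets Condition \ref{cond:nonEis}, then every irreducible $\GL_3(\Q_\ell)$-subrepresentation of $\cH$ is generic.
\end{thm}

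When $K_\ell=\GL_3(\Z_\ell)$, let $K_0(\ell)\subset K$ consist of the matrices whose last row is congruent to $(0,0,*)$ modulo $\ell$. There are three degeneracy maps from level $K$ to level $K_0(\ell)$, and three trace maps in the other direction (see Section \ref{sec:cors}). We call a class of level $K_0(\ell)$ \emph{$\ell$-new} if its three traces vanish.

\begin{cor}\label{cor:inj}
Suppose that $\fm$ meets Condition \ref{cond:nonEis} and that $K_\ell=\GL_3(\Z_\ell)$. Then the sum of the degeneracy maps
\[
\iota:H^2(X_K,V)_\fm^{\oplus3}\longrightarrow H^2(X_{K_0(\ell)},V)_\fm
\]
is injective.
\end{cor}

\begin{cor}[Level raising]\label{cor:raise}
In the setting of Corollary \ref{cor:inj}, suppose that $H^2(X_K,V)_\fm\neq0$ and that the eigenvalues $\alpha_1,\alpha_2,\alpha_3$ of $\rho(\Frob_\ell)$ satisfy $\alpha_i=\ell\alpha_j$ for some $i\neq j$. Then $H^2(X_{K_0(\ell)},V)$ contains a nonzero $\ell$-new class killed by $\fm$.
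\end{cor}

\subsection{Connections with conjectures}
Clozel, Harris, and Taylor introduced their conjecture in order to prove non-minimal automorphy lifting theorems. Taylor found a way around it \cite{Tay}, which Calegari and Geraghty carried over to $\GL_n$ over number fields \cite{CG}. That argument does not describe the cohomology as a representation of the group at $\ell$. Such a description is expected to come from the mod $p$ local Langlands correspondence of Emerton and Helm \cite{EH}, whose representations all have generic socle. Theorem \ref{thm:main} establishes this feature of the expected answer for $\GL_3$ over $\Q$.

\subsection{The approach in this paper}
The classes in $\cH$ are modular symbols, and a modular symbol on $\GL_3$ is determined by the restrictions of its translates to $\GL_2$. We compare two properties of these restrictions.

The first is local at $\ell$. A pairing between a non-generic representation of $\GL_3(\Q_\ell)$ and a fixed representation of $\GL_2(\Q_\ell)$ can be deformed along unramified twists only to bounded order. The second is global. After multiplication by the Rankin--Selberg Euler factor at an auxiliary prime $q$, a restriction deforms along the characters of $p$-power order and conductor $q$. Varying $q$ makes the order of this deformation arbitrarily large. So a non-generic submodule forces the Euler factors to kill all of its restrictions.

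This constraint alone does not always give a contradiction. For example, if $\rho$ is the adjoint of a $2$-dimensional representation, then every $\rho(g)$ has the eigenvalue $1$, and the Euler factors can vanish identically. We therefore prove a second norm relation, at Iwahori level, in which one Frobenius eigenvalue is removed from the Euler factor. A spherical vector is a sum of three vectors to which this relation applies, one for each standard copy of $\GL_2$ in $\GL_3$.

\subsubsection{Organization of the paper}
Section \ref{sec:setting} fixes conventions and proves the local bound at $\ell$, along with a lemma on the image of $\rho$. Section \ref{sec:symbols} concerns modular symbols and their restrictions. The norm relations are proved in Section \ref{sec:norm}. Section \ref{sec:proof} contains the proofs of Theorem \ref{thm:main} and its corollaries.

\subsubsection{Directions not pursued here}
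We do not consider $\ell=p$. We also do not consider $\GL_n$ for $n\geq4$, where the cuspidal range begins above the degree of modular symbols. Finally, Corollary \ref{cor:raise} is a statement modulo $p$, and we do not claim that the new class lifts to characteristic $0$.

\subsection{Relation to other developments for Rankin--Selberg periods}
Restriction of cohomology from $\GL_n$ to $\GL_{n-1}$ is a standard tool in the study of critical values \cite{KMS}. Our deformed symbols are analogues of the elements of Mazur and Tate \cite{MT}. Tame norm relations for $\GL_n\times\GL_{n-1}$ were proved by Lai and Skinner for use in Euler systems \cite{LS} (see also \cite{CFL}), and Theorem \ref{thm:norm}(1) is a mod $p$ relation of the same kind. We prove it with the Brauer homomorphism for Hecke algebras, which is due to Treumann and Venkatesh \cite{TV}. The induction in the proof of Corollary \ref{cor:inj} is a variant of Shintani's recursion for Whittaker functions \cite{Shi}.

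\section{Our setting}\label{sec:setting}
We fix notation (\S\ref{sec:conv}) and then prove two lemmas, one about $\GL_3(\Q_\ell)$ (\S\ref{sec:local}) and one about $\rho$ (\S\ref{sec:image}). From now on, $\fm$ meets Condition \ref{cond:nonEis}.

\subsection{Conventions}\label{sec:conv}
We write $\A_f$ for the finite adeles of $\Q$. For a neat compact open subgroup $K\subset\GL_n(\A_f)$, we set
\[
X_K=\GL_n(\Q)\backslash\big(\GL_n(\R)/\R^\times\mathrm{O}(n)\times\GL_n(\A_f)/K\big).
\]
We embed $\GL_2$ in $\GL_3$ by $h\mapsto\diag(h,1)$, and we denote the standard basis vectors by $e_i$.

A double coset $\bigsqcup_jg_jJ$ acts on $J$-fixed vectors by $v\mapsto\sum_jg_jv$. The operator $T_{r,i}$ is the $\GL_3(\Z_r)$-double coset of the diagonal matrix with $i$ entries $r$ and the rest $1$. The corresponding operators for $\GL_2$ are written $S_{r,i}$, and
\[
Q_r(X)=X^2-S_{r,1}X+rS_{r,2}.
\]
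Given a prime $q$, we write $I\subset\GL_2(\Z_q)$ for the matrices that are upper triangular modulo $q$. On $I$-fixed vectors, we have the operator
\[
Y=\sum_{t\bmod q}\begin{pmatrix}q&t\\0&1\end{pmatrix}.
\]
We denote the resultant of two monic polynomials by $\Res$. Frobenius elements are geometric. We put
\[
G_\Q=\Gal(\overline\Q/\Q)\ \supset\ G_\infty=\Gal(\overline\Q/\Q(\mu_{p^\infty}))\ \supset\ G^{\mathrm{der}}=\Gal(\overline\Q/\Q^{\mathrm{ab}}).
\]

\subsection{Non-generic representations}\label{sec:local}
Let $N\subset\GL_3(\Q_\ell)$ be the upper triangular unipotent subgroup. Fix a character $\psi:\Q_\ell\to k^\times$ with kernel $\Z_\ell$, and set $\psi(n)=\psi(n_{12}+n_{23})$ for $n\in N$. A smooth representation $\pi$ is \emph{generic} if its space of twisted coinvariants $\pi_{N,\psi}$ is nonzero.

We use the following facts about smooth $k$-representations of $\GL_n(\Q_\ell)$, valid for every $p\neq\ell$ \cite[Chapter II and III.1]{Vig}. Irreducible representations are admissible and have central characters. Finitely generated admissible representations have finite length. Jacquet functors and Bernstein--Zelevinsky derivatives are exact and preserve finite length.

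\begin{lem}\label{lem:local}
Let $\pi$ be an irreducible non-generic representation of $\GL_3(\Q_\ell)$, and let $\xi$ be a representation of $H=\GL_2(\Q_\ell)$ of finite length. There is a nonzero $D\in k[X]$ with the following property. If $A$ is a commutative $k$-algebra, $z\in A^\times$, and $b:\pi\times\xi\to A$ is a $k$-bilinear map with
\begin{equation}\label{eq:equiv}
b(hv,hw)=z^{\val(\det h)}b(v,w)\qquad(h\in H),
\end{equation}
then $D(z)b=0$.
\end{lem}

\begin{proof}
Let $N'$ be the unipotent radical of the standard parabolic subgroup of type $(2,1)$. Let $H_1\subset H$ be the subgroup with last row $(0,1)$, and let $N''$ be its unipotent radical. The third derivative of $\pi$ is zero. So the Bernstein--Zelevinsky filtration (\cite[\S3]{BZ}, \cite[III.1]{Vig}) reduces to an exact sequence of $H$-modules
\[
0\to\cInd_{H_1}^H\tau\to\pi\to\pi_{N'}\to0.
\]
Here $\tau$ is a twist of the second derivative of $\pi$, so it is a finite-dimensional representation of $H_1/N''\cong\Q_\ell^\times$.

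By Frobenius reciprocity, the restriction of $b$ to $(\cInd\tau)\times\xi$ corresponds to a bilinear map $b':\tau'\times\xi\to A$ satisfying \eqref{eq:equiv} for $h\in H_1$, where $\tau'$ is the twist of $\tau$ by a modulus character. This map factors through the finite-dimensional space $\tau'\otimes\xi_{N''}$. If $D_1$ is the characteristic polynomial of $\diag(\ell,1)$ on that space, then $D_1(z)b'=0$. Hence $D_1(z)b$ factors through $\pi_{N'}\otimes\xi$. Both factors have finite length, so the central element $\diag(\ell,\ell)$ satisfies a nonzero polynomial $D_2$ on their tensor product. We take $D(X)=D_1(X)D_2(X^2)$.
\end{proof}

\subsection{\texorpdfstring{The image of $\rho$}{The image of rho}}\label{sec:image}

\begin{lem}\label{lem:image}
There is an element $g_0\in G^{\mathrm{der}}$ such that $\rho(g_0)$ is nontrivial of order prime to $p$ and the following holds. If $\sigma:G_\Q\to\GL_2(k)$ is continuous and semisimple, and $\sigma(g)$ and $\rho(g)$ have a common eigenvalue for every $g\in G^{\mathrm{der}}$, then $\sigma(g_0)=1$.
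\end{lem}

\begin{proof}
The finite group $\Gamma=\rho(G_\Q)$ is not abelian. Let $B$ be a minimal nontrivial normal subgroup of $\Gamma$ contained in $[\Gamma,\Gamma]=\rho(G^{\mathrm{der}})$. Since $\rho$ is irreducible, $B$ is not a $p$-group. Choose $g_0\in G^{\mathrm{der}}$ mapping to a nontrivial element of $B$ of order prime to $p$.

Let $\sigma$ be as in the statement. For $g\in G^{\mathrm{der}}\cap\ker\rho$, the matrix $\sigma(g)$ has determinant $1$ and eigenvalue $1$, so it is unipotent. This subgroup is normal and $\sigma$ is semisimple, so $\sigma$ is trivial on it. Thus $\sigma$ induces a homomorphism $\bar\sigma:[\Gamma,\Gamma]\to\SL_2(k)$ compatible with conjugation by $G_\Q$. Suppose that $\bar\sigma(B)\neq1$. By minimality, $\bar\sigma$ is injective on $B$.

If $B$ is not abelian, it is a product of non-abelian simple groups. By Dickson's classification of the finite subgroups of $\SL_2(k)$, we then have $p=2$ and $B\cong\SL_2(\F_{2^a})$. The irreducible $k$-representations of this group have dimension a power of $2$. But Clifford's theorem shows that $\rho|_B$ is either irreducible or a sum of characters, a contradiction.

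If $B$ is abelian, then $\bar\sigma(B)$ is diagonalizable. So $\Gamma$ acts on $B$ through $\{\pm1\}$, and a subgroup of index at most $2$ centralizes $B$. That subgroup acts irreducibly on $k^3$, because $3$ is odd. Hence $B$ consists of scalars of determinant $1$, and has order $3$. Then $\sigma(G_\Q)$ commutes with a matrix with two distinct eigenvalues, so it is abelian. This makes $\bar\sigma$ trivial, again a contradiction.
\end{proof}

\section{\texorpdfstring{Modular symbols on $\GL_3$ and $\GL_2$}{Modular symbols on GL3 and GL2}}\label{sec:symbols}
We describe cohomology by modular symbols (\S\ref{sec:ms}), define their restriction to $\GL_2$ (\S\ref{sec:res}), and record what we need about Galois representations for $\GL_2$ (\S\ref{sec:gal}).

\subsection{Modular symbols}\label{sec:ms}
Let $\St_n$ be the Steinberg module, i.e.\ the reduced homology in degree $n-2$ of the Tits building of $\Q^n$. It is generated by the classes $[v_1,\dots,v_n]$ of apartments, indexed by bases of $\Q^n$ \cite{AR}. These classes depend only on the lines $\Q v_i$ and are alternating. Setting $[v_1,\dots,v_n]=0$ for dependent nonzero vectors, we have $\sum_i(-1)^i[v_0,\dots,\widehat{v_i},\dots,v_n]=0$.

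\begin{defi}
A \emph{modular symbol on $\GL_n$} is a function $\varphi:\St_n\times\GL_n(\A_f)\to k$ that is additive in the first variable, is right invariant under an open subgroup in the second, and satisfies $\varphi(\gamma a,\gamma g)=\varphi(a,g)$ for $\gamma\in\GL_n(\Q)$. We write $\cS_n$ for the space of modular symbols, with $\GL_n(\A_f)$ acting by right translation.
\end{defi}

The Borel--Serre bordification of the symmetric space is contractible, and its boundary has the homotopy type of the Tits building \cite{BS}. So, for neat $K$,
\[
H^i_c(X_K,k)=0\quad(i<n-1),\qquad H^{n-1}_c(X_K,k)=\cS_n^K,
\]
compatibly with the action of $\GL_n(\A_f)$. In particular, $\cS_n$ is admissible.

For $n=3$, the boundary cohomology vanishes after localization at $\fm$ \cite[Theorem 4.2]{NT}. Applying the Hochschild--Serre spectral sequence to a cover that trivializes $V$, we obtain
\begin{equation}\label{eq:H2}
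H^2(X_K,V)_\fm=\big((\cS_3\otimes V)^K\big)_\fm .
\end{equation}
It follows that $\cH^{K'_\ell}=H^2(X_{K^\ell K'_\ell},V)_\fm$ for every open subgroup $K'_\ell\subset K_\ell$.

\subsection{\texorpdfstring{Restriction from $\GL_3$ to $\GL_2$}{Restriction from GL3 to GL2}}\label{sec:res}
The module $\St_2$ is presented by the relations $[v_1,v_2]+[v_2,v_3]=[v_1,v_3]$. So $[v_1,v_2]\mapsto[v_1,v_2,e_3]$ defines a $\GL_2(\Q)$-equivariant map $\St_2\to\St_3$. It induces a $\GL_2(\A_f)$-equivariant map
\[
\res:\cS_3\to\cS_2,\qquad(\res\varphi)([v_1,v_2],h)=\varphi([v_1,v_2,e_3],h).
\]
We also put $\lambda(\varphi)=\varphi([e_1,e_2,e_3],1)$. The functional $\lambda$ factors through $\res$.

\begin{lem}\label{lem:detect}
If $\varphi\in\cS_3$ is nonzero, then $\lambda(g\varphi)\neq0$ for some $g\in\GL_3(\A_f)$. Moreover, $\lambda(w\varphi)=\det(w)\lambda(\varphi)$ for each permutation matrix $w\in\GL_3(\Q)\subset\GL_3(\A_f)$.
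\end{lem}

\begin{proof}
For $\gamma\in\GL_3(\Q)$, we have $\varphi(\gamma[e_1,e_2,e_3],g)=\lambda(\gamma^{-1}g\varphi)$. Both assertions follow, since the classes of apartments generate $\St_3$ and are alternating.
\end{proof}

\subsection{\texorpdfstring{Galois representations for $\GL_2$}{Galois representations for GL2}}\label{sec:gal}

\begin{prop}\label{prop:gal}
There are endomorphisms $s_1(g),s_2(g)$ of $\cS_2$, for $g\in G_\Q$, with the following properties. Put $Q_g(X)=X^2-s_1(g)X+s_2(g)$, and let $U=\prod_rU_r\subset\GL_2(\A_f)$ be a compact open subgroup.
\begin{enumerate}
\item The $s_j(g)$ preserve $\cS_2^U$, and their restrictions to it are class functions on a finite quotient of $G_\Q$. If $r\neq p$ and $U_r=\GL_2(\Z_r)$, then $Q_{\Frob_r}=Q_r$ on $\cS_2^U$.
\item On a simultaneous eigenvector, $Q_g(X)$ acts as $\det(X-\sigma(g))$ for a continuous semisimple $\sigma:G_\Q\to\GL_2(k)$.
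\item Suppose that $q\neq p$ and $U_q=I$. Then, on $\cS_2^U$, we have $Q_g=(X-1)^2$ for $g$ in an inertia group at $q$, and $Q_g(Y)=0$ for each Frobenius element $g$ at $q$.
\end{enumerate}
\end{prop}

\begin{proof}
Shrinking $U_p$, we may assume that $U$ is neat. Then $X_U$ is a disjoint union of modular curves, $H^1_c(X_U,\Z_p)$ is free, and $\cS_2^U=H^1_c(X_U,\Z_p)\otimes k$.

The unramified Hecke operators act semisimply on $H^1_c(X_U,\overline\Q_p)$. Each eigensystem comes from a cusp form or an Eisenstein series of weight $2$, so it has an associated Galois representation. Let $s_1(g)$ and $s_2(g)$ act on each eigenspace by the trace and determinant of that representation. By the Chebotarev density theorem, these operators are limits of Hecke operators. They therefore preserve $H^1_c(X_U,\Z_p)$ and are compatible as $U$ varies. Reducing modulo $p$ gives (1) and (2).

By local-global compatibility \cite{Car}, an eigensystem of Iwahori level at $q$ has unipotent inertia there. Its local component is a subquotient of the unramified principal series whose Hecke polynomial is the characteristic polynomial of Frobenius. That polynomial kills $Y$ on the $I$-fixed vectors. This proves (3).
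\end{proof}

On any given $\cS_2^U$, each $s_j(g)$ agrees with Hecke operators at arbitrarily large primes. So the $s_j(g)$ commute with each other and with $\GL_2(\A_f)$, and they preserve every subrepresentation of $\cS_2$.

\section{Norm relations at an auxiliary prime}\label{sec:norm}
Throughout this section, $q$ is a prime with $q\equiv1\bmod p$, so that $q=1$ in $k$. We drop $q$ from the notation for Hecke operators and Hecke polynomials. We state the norm relations in \S\ref{sec:normmain} and prove them in \S\ref{sec:brauer} and \S\ref{sec:normproof}. In \S\ref{sec:twist}, we use them to deform restrictions of modular symbols.

\subsection{Main results for norm relations}\label{sec:normmain}
Let $\cM$ be the $k$-vector space whose basis is the set of $\Z_q$-lattices in $\Q_q^3$, and put $\Lambda_0=\Z_q^3$. The group $\GL_3(\Q_q)$ acts on $\cM$. This action commutes with the operators
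\[
T_i[\Lambda]=\sum_{q\Lambda\subset\Lambda'\subset\Lambda,\ [\Lambda:\Lambda']=q^i}[\Lambda'].
\]
If $\varphi\in\cS_3$ is fixed by $\GL_3(\Z_q)$, then $[g\Lambda_0]\mapsto g\varphi$ defines an equivariant map $\cM\to\cS_3$. We write it as $m\mapsto m\varphi$. It satisfies $(T_im)\varphi=m(T_i\varphi)$.

Let $J$ be $\GL_2(\Z_q)$ or $I$. We say that $m\in\cM$ is \emph{$J$-free} if $m$ is fixed by $J$ and no lattice in its support is fixed by an element of $J$ of order $p$.

For a sublattice $\Lambda'\subset\Lambda_0$ of index $q$, put $c_0(\Lambda')=[\Lambda_0]$. For $j\geq1$, let $c_j(\Lambda')$ be the sum of the lattices $\Lambda''\subset\Lambda'$ with $\Lambda_0/\Lambda''$ cyclic of order $q^j$. The polynomial ring $\cA=k[T_1,T_2,T_3,Y,S_2]$ acts on $\cM^I$. For an $I$-stable set $\cY$ of index $q$ sublattices of $\Lambda_0$, we define an $\cA$-linear map
\[
\ev_\cY:\cA[Z]\to\cM^I,\qquad Z^j\mapsto\sum_{\Lambda'\in\cY}c_j(\Lambda').
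\]
Finally, we put
\[
B(X,Z)=\frac{P(X)-P(Z)}{X-Z},\qquad E=B(Y,Z)\cdot Y^2B(S_2/Y,Z).
\]
Since $B$ has degree $2$ in $X$, we have $E\in\cA[Z]$.

\begin{thm}\label{thm:norm}\
\begin{enumerate}
\item The element $\Res(P,Q)[\Lambda_0]$ is $\GL_2(\Z_q)$-free.
\item If no lattice in $\cY$ contains $e_3$, then $\ev_\cY(fE)$ is $I$-free for every $f\in\cA[Z]$.
\end{enumerate}
\end{thm}

\subsubsection{Strategy}
Every element of order $p$ in $J$ is conjugate in $J$ to a diagonal matrix. So it suffices to show that our elements have coefficient $0$ at each lattice fixed by a diagonal $u\in\GL_2(\Z_q)$ of order $p$. On these lattices, the Hecke polynomials factor according to the eigenspaces of $u$. The vanishing comes from the factors with eigenvalue different from $1$.

\subsection{Restriction to fixed lattices}\label{sec:brauer}
In this subsection, we allow lattices in $\Q_q^n$ for any $n$, with $P(X)=\sum_i(-1)^iT_iX^{n-i}$ and $T_0=1$. We write $d_i$ for the diagonal matrix with $q$ in position $i$ and $1$ elsewhere.

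Let $C$ be a subgroup of the diagonal group $\mu_p^n$, and let $\Q_q^n=\bigoplus_\zeta V_\zeta$ be the decomposition into its eigenspaces. The lattices fixed by $C$ are the direct sums of lattices in the $V_\zeta$. For $m\in\cM$, let $\Br(m)$ be obtained by discarding all other lattices. If $m$ is fixed by $C$, then
\begin{equation}\label{eq:brauer}
\Br(P(X)m)=\prod_\zeta P_\zeta(X)\,\Br(m),
\end{equation}
where $P_\zeta$ is the Hecke polynomial for lattices in $V_\zeta$. Indeed, the coefficient of a fixed lattice in $T_im$ is a sum over its neighbors. The neighbors that are not fixed fall into $C$-orbits of size divisible by $p$, and so contribute $0$.

\begin{lem}\label{lem:cj}
For each $j\geq0$, we have
\[
\sum_{i=0}^n(-1)^iT_i\,c_{j+n-i}(\Lambda')=0\qquad\text{and}\qquad\sum_{\Lambda'}c_j(\Lambda')=\mathsf p_j[\Lambda_0].
\]
Here the second sum runs over all index $q$ sublattices of $\Lambda_0$, and $\mathsf p_j\in k[T_1,\dots,T_n]$ is the $j$-th power sum of the roots of $P$.
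\end{lem}

\begin{proof}
In the first identity, we may assume that $\Lambda'=d_n\Lambda_0$. Both sides of each identity are then fixed by an Iwahori subgroup containing the diagonal matrices in $\GL_n(\Z_q)$. Each orbit of that subgroup contains a diagonal lattice. So it suffices to check the identities after applying $\Br$ for $C=\mu_p^n$. In this case, $P(X)$ becomes $\prod_i(X-d_i)$ and $c_j(d_i\Lambda_0)$ becomes $d_i^j[\Lambda_0]$, and both identities are clear.
\end{proof}

In particular, $\ev_\cY$ kills the ideal generated by $P(Z)$.

\subsection{Proof of the norm relations}\label{sec:normproof}

\begin{proof}[Proof of Theorem \ref{thm:norm}]
Let $u=\diag(\zeta_1,\zeta_2,1)$ have order $p$, and take $C=\langle u\rangle$. We must show that $\Br$ kills the elements in the theorem. Write $P_1$ for the factor in \eqref{eq:brauer} attached to the eigenspace $V_1\ni e_3$, and write $P_*$ for the product of the other factors. There are two cases.

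\emph{Case $\zeta_1\neq\zeta_2$.} Among the cosets defining $S_1$, only those of $d_1$ and $d_2$ are fixed by $u$. Among those defining $Y$, only that of $d_1$ is fixed. As in the proof of \eqref{eq:brauer}, it follows that $\Br$ carries $Q(X)$, $Y$, and $S_2$ to $(X-d_1)(X-d_2)$, $d_1$, and $d_1d_2$. Choose $i\in\{1,2\}$ with $\zeta_i\neq1$. Then $V_{\zeta_i}=\Q_qe_i$, so $X-d_i$ divides $P_*(X)$.

\emph{Case $\zeta_1=\zeta_2$.} Now $\Br$ commutes with $\GL_2(\Q_q)$, and $P_*=X^2-T_1^*X+T_2^*$ is the Hecke polynomial for lattices in $\Q_q^2$. Let $\delta=[\Z_q^2\oplus L]$ for a lattice $L\subset\Q_qe_3$. We have $S_j\delta=T_j^*\delta$. Also, $Y\delta=T_1^*\delta-d_2\delta$ and $Yd_2\delta=qT_2^*\delta$. Hence
\begin{equation}\label{eq:central}
Q(X)\delta=P_*(X)\delta\qquad\text{and}\qquad P_*(Y)\delta=0.
\end{equation}

In each case, the resulting operators commute with the coefficients of $P_1$ and $P_*$. Work in the commutative algebra generated by the coefficients of $P_1$, $P_*$, and the image of $Q$. Modulo the annihilator of $[\Lambda_0]$, the polynomials $P_1P_*$ and $Q$ have a common monic factor of positive degree. So their resultant kills $[\Lambda_0]$, which proves (1).

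For (2), let $\bar\cA$ be the commutative algebra generated by the coefficients of $P_1$ and $P_*$ and the images of $Y$ and $S_2$, together with $d_1^{\pm1}$ in the first case. Then $\Br\circ\ev_\cY$ factors through an $\bar\cA$-linear map $\overline\ev$ on $\bar\cA[Z]$.

Suppose that $j\geq1$ and that $\Lambda''$ occurs in $c_j(\Lambda')$ with $\Lambda'\in\cY$. Since $e_3\notin\Lambda'$, the cyclic group $\Lambda_0/\Lambda''$ is generated by $e_3$. So if $\Lambda''$ is fixed by $u$, then $\Lambda'$ is fixed by $u$, and both lattices differ from $\Lambda_0$ only in $V_1$. Also, $\#\cY\equiv\#\cY^u\bmod p$. Thus, for all $j\geq0$, the element $\overline\ev(Z^j)$ is the sum over $\Lambda'\in\cY^u$ of the elements $c_j(\Lambda'\cap V_1)$ formed in $V_1$, with the other components of $\Lambda_0$ unchanged. By Lemma \ref{lem:cj} for $V_1$, the map $\overline\ev$ kills the ideal $(P_1(Z))$.

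Modulo this ideal, we have
\[
B(X,Z)\equiv P_*(X)\,\frac{P_1(X)-P_1(Z)}{X-Z}.
\]
In the first case, $E$ becomes $d_1^2B(d_1,Z)B(d_2,Z)$, which is $0$ modulo $P_1(Z)$. In the second case, $E$ is a multiple of $P_*(Y)$ modulo $P_1(Z)$, and $P_*(Y)$ kills each $\overline\ev(Z^j)$ by \eqref{eq:central}. This proves (2).
\end{proof}

\subsection{Deforming restrictions}\label{sec:twist}
Suppose that $q\equiv1\bmod2p^e$, and let $\Delta$ be the quotient of $\F_q^\times$ of order $p^e$. The ring $k[\Delta]$ is local, and its maximal ideal is the kernel of the augmentation $\epsilon$. If $z\in\Delta$ has order greater than $d$, then $(z-1)^d\neq0$ in $k[\Delta]$.

Since $-1$ is trivial in $\Delta$, the map $\Z_q^\times\to\Delta$ extends uniquely to a character $\chi:\A_f^\times/\Q^\times\to\Delta$ unramified away from $q$. For a prime $r\neq q$, the value of $\chi$ on a uniformizer at $r$ is the class of $r^{-1}$. We also write $\chi$ for $\chi\circ\det$ on $\GL_2(\A_f)$. Multiplication by this function is an automorphism of the $k[\Delta]$-module $\cS_2\otimes k[\Delta]$.

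\begin{lem}\label{lem:twist}
Let $m\in\cM$ be $J$-free. There is an element $\tilde m\in\cM\otimes k[\Delta]$ such that, for each $\varphi\in\cS_3$ fixed by $\GL_3(\Z_q)$, the symbol
\[
\Theta(\varphi)=\chi^{-1}\cdot\res(\tilde m\varphi)\in\cS_2\otimes k[\Delta]
\]
has the following properties.
\begin{enumerate}
\item It is fixed by $J$, and $\epsilon(\Theta(\varphi))=\res(m\varphi)$.
\item We have $\Theta(h\varphi)=\chi(h)\,h\Theta(\varphi)$ for each $h\in\GL_2(\A_f)$ with $h_q=1$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Lambda$ lie in the support of $m$. Its stabilizer $J_\Lambda$ has an open pro-$q$ subgroup and no element of order $p$, so $\chi(J_\Lambda)=1$. To define $\tilde m$, replace each orbit sum $\sum_{u\in J/J_\Lambda}[u\Lambda]$ in $m$ by $\sum_{u\in J/J_\Lambda}\chi(u)^{-1}[u\Lambda]$. Then $\epsilon(\tilde m)=m$, and $u\tilde m=\chi(u)\tilde m$ for $u\in J$. Both properties now follow from the equivariance of $\res$.
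\end{proof}

By (2), a compact subgroup of $\GL_2(\A_f)$ that is trivial at $q$ and fixes $\varphi$ also fixes $\Theta(\varphi)$.

\section{\texorpdfstring{Proof of main theorem about Ihara's lemma for $\GL_3$}{Proof of main theorem about Ihara's lemma for GL3}}\label{sec:proof}
We prove Theorem \ref{thm:main} in \S\ref{sec:euler}--\S\ref{sec:end} and deduce its corollaries in \S\ref{sec:cors}.

Let $\cS_3[\rho]$ consist of the $\varphi\in\cS_3$ such that $P_r(X)\varphi=\det(X-\rho(\Frob_r))\varphi$ for all but finitely many $r$. Fix an irreducible non-generic representation $\pi$ of $\GL_3(\Q_\ell)$, and let $\Pi$ be the sum of all copies of $\pi$ in $\cS_3[\rho]$. Then $\Pi$ is stable under $\GL_3(\A_f)$, so
\[
\cW=\res(\Pi)
\]
is a subrepresentation of $\cS_2$. Our goal is to show that $\Pi=0$.

\subsection{Vanishing of Euler factors}\label{sec:euler}

\begin{prop}\label{prop:euler}
For each $g\in G_\infty$, the operator $\Res\big(\det(X-\rho(g)),Q_g(X)\big)$ kills $\cW$.
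\end{prop}

\begin{proof}
It suffices to treat $\res\varphi$ for $\varphi$ in a single copy $\pi\subset\cS_3[\rho]$. Choose a compact open subgroup $U=\prod_rU_r\subset\GL_2(\A_f)$ that fixes $\varphi$, with $U_\ell$ a pro-$\ell$ group. Then $U^\ell$ fixes all of $\pi$.

The representation $\cS_2^{U^\ell}$ of $\GL_2(\Q_\ell)$ is admissible. The $U_\ell$-fixed vectors in its smooth dual form the dual space of $\cS_2^U$. They generate a representation $\xi$ of finite length. Let $D$ be the polynomial attached to $\pi$ and $\xi$ by Lemma \ref{lem:local}, and let $d$ be its order of vanishing at $1$.

We now choose an auxiliary prime. Let $L/\Q$ be a finite Galois extension through which $\rho$ and the restrictions of $s_1,s_2$ to $\cS_2^U$ factor. Choose $c$ with $p^c>2[L:\Q]$. The real field $\Q(\ell^{1/p^c})$ has degree $p^c$, and its only subfields that are Galois over $\Q$ have degree at most $2$. Hence $\ell^{1/p^c}\notin L(\mu_{p^\infty})$. Without changing $g$ on $L(\mu_{p^\infty})$, we may therefore assume that $g$ moves $\ell^{1/p^c}$.

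Choose $e\geq c$ with $p^{e-c}\geq d$. By the Chebotarev density theorem, there are arbitrarily large primes $q$ whose Frobenius in $L(\mu_{2p^e},\ell^{1/p^c})$ is conjugate to $g$. For such a prime, $q\equiv1\bmod2p^e$, and $\ell$ is not a $p^c$-th power modulo $q$. So the class $z\in\Delta$ of $\ell^{-1}$ has order greater than $p^{e-c}\geq d$. We take $q$ so large that $U_q=\GL_2(\Z_q)$, that $\GL_3(\Z_q)$ fixes $\pi$, and that $P_q(X)$ acts on $\pi$ as $\det(X-\rho(g))$.

Apply Lemma \ref{lem:twist} to $m=\Res(P,Q)[\Lambda_0]$, which is $\GL_2(\Z_q)$-free by Theorem \ref{thm:norm}(1). We obtain a map $\Theta:\pi\to\cS_2^{U^\ell}\otimes k[\Delta]$. The pairing
\[
b:\pi\times\xi\to k[\Delta],\qquad b(v,w)=\langle\Theta(v),w\rangle,
\]
satisfies \eqref{eq:equiv}. Hence $D(z)b=0$. Since $k[\Delta]$ is local, this gives $(z-1)^db=0$. But $(z-1)^d\neq0$, so no value of $b$ is a unit. Applying $\epsilon$, we find that $\res(m\varphi)\in\cS_2^U$ is killed by every linear functional. Therefore
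\[
\Res\big(\det(X-\rho(g)),Q_g(X)\big)\res\varphi=\res(m\varphi)=0.\qedhere
\]
\end{proof}

\subsection{Vanishing at Iwahori level}\label{sec:iwahori}
The integer $d$ above depends on the level, so the same argument cannot be used when $q$ divides the level. We instead apply Proposition \ref{prop:euler} to an element of inertia.

\begin{prop}\label{prop:iwahori}
Let $q\notin\Sigma$ be a prime with $q\equiv1\bmod2p^3$. If $\varphi\in\Pi$ is fixed by $\GL_3(\Z_q)$ and $m\in\cM$ is $I$-free, then $\res(m\varphi)=0$.
\end{prop}

\begin{proof}
Apply Lemma \ref{lem:twist} with $e=3$ and $J=I$. Put $\Theta=\Theta(\varphi)$ and
\[
\Psi=\chi\cdot\Theta=\res(\tilde m\varphi)\in\cW\otimes k[\Delta].
\]
View $\chi$ also as a character of $\Gal(\Q(\mu_q)/\Q)$, sending $\Frob_r$ to the value of $\chi$ on a uniformizer at $r$. For $j=1,2$, the identity
\[
s_j(g)\Psi=\chi(g)^j\,\big(\chi\cdot s_j(g)\Theta\big)
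\]
holds for $g=\Frob_r$ and almost all $r$, by the definition of the Hecke operators. By the Chebotarev density theorem, it holds for all $g\in G_\Q$.

Take $g$ in an inertia group at $q$ such that $\chi(g)$ generates $\Delta$. Then $g\in G_\infty$ and $\rho(g)=1$. Since $\Theta$ is fixed by $I$, Proposition \ref{prop:gal}(3) gives $Q_g(X)\Psi=(X-\chi(g))^2\Psi$. Proposition \ref{prop:euler} then gives
\[
(1-\chi(g))^6\Psi=Q_g(1)^3\Psi=0.
\]
As $p^3>6$, no value of $\Psi$ is a unit. Hence $\res(m\varphi)=\epsilon(\Psi)=0$.
\end{proof}

\subsection{Completion of the proof}\label{sec:end}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that the non-generic representation $\pi$ embeds in $\cH$. Shrink $K_p$ so that it acts trivially on $V$. By \eqref{eq:H2}, the representation $\pi$ embeds in $(\cS_3^{K^\ell})_\fm$. The homomorphisms from $\pi$ to this representation form a finite-dimensional space on which $\fm$ acts nilpotently. So some embedding is killed by $\fm$, and $\Pi\neq0$. By Lemma \ref{lem:detect}, there is a $\varphi\in\Pi$ with $\lambda(\varphi)\neq0$. In particular, $\cW\neq0$.

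\emph{Step 1: Choice of $q$.} We say that $\sigma$ \emph{occurs} if it is attached to an eigenvector in $\cW$ by Proposition \ref{prop:gal}(2). By Proposition \ref{prop:euler}, the matrices $\sigma(g)$ and $\rho(g)$ then have a common eigenvalue for every $g\in G_\infty$. Let $g_0$ be as in Lemma \ref{lem:image}, so that $\sigma(g_0)=1$ whenever $\sigma$ occurs. Some $\sigma$ does occur, so $\rho(g_0)$ has the eigenvalue $1$. It is also semisimple, nontrivial, and of determinant $1$. Hence its characteristic polynomial is
\[
(X-1)R(X),\qquad R(X)=(X-\beta)(X-\beta^{-1}),\qquad\beta\neq1.
\]

Choose $M$ such that $\varphi$ is fixed by the principal congruence subgroup of level $M$ in $\GL_3(\widehat\Z)$. Choose a prime $q\notin\Sigma$ with a Frobenius element $F\in G_\Q$ such that
\[
q\equiv1\bmod2p^3M,\qquad\rho(F)=\rho(g_0),\qquad P_q(X)\varphi=(X-1)R(X)\varphi.
\]
This is possible because $g_0\in G^{\mathrm{der}}$. For each permutation matrix $w$, the symbol $w\varphi$ has the same level and the same eigenvalues at $q$. Let $U\subset\GL_2(\widehat\Z)$ be the subgroup that has component $I$ at $q$ and is principal of level $M$ elsewhere.

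\emph{Step 2: On $\cW^U$, we have $S_{q,2}=1$, and $Y$ is unipotent.} Rational scalars act trivially on $\cS_2$. So $S_{r,2}=1$ on $\cS_2^U$ for every prime $r\equiv1\bmod M$, including $r=q$.

Let $y$ be an eigenvalue of $Y$ on $\cW^U$. Choose a corresponding eigenvector that is also an eigenvector for the $s_j(g)$, and let $\sigma$ be attached to it. By Proposition \ref{prop:gal}(3), $y$ is an eigenvalue of $\sigma(F)$. We have $\det\sigma(\Frob_r)=1$ for almost all $r\equiv1\bmod pM$. So $\det\sigma$ factors through $\Gal(\Q(\mu_{pM})/\Q)$, and $\det\sigma(F)=1$.

Let $F'$ be the prime-to-$p$ part of $F$ in the procyclic group that $F$ generates. Then $F'\in G_\infty$, $\rho(F')=\rho(g_0)$, and $\sigma(F')$ has the same eigenvalues as $\sigma(F)$. The element $F'g_0^{-1}$ lies in $G_\infty\cap\ker\rho$, so $\sigma(F'g_0^{-1})=\sigma(F')$ has the eigenvalue $1$. Thus both eigenvalues of $\sigma(F)$ are $1$, and $y=1$.

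\emph{Step 3: Vanishing of three partial sums.} Write $R(Z)=\sum_jR_jZ^j$. For a set $\cY$ of index $q$ sublattices of $\Lambda_0$, put
\[
m_\cY=\sum_{\Lambda'\in\cY}\sum_jR_j\,c_j(\Lambda').
\]
For $i=0,1,2$, let $\cY_i$ consist of the index $q$ sublattices that contain $e_1,\dots,e_i$ but not $e_3$. Each $\cY_i$ is stable under $I$. Let $\varphi'=w\varphi$ for a permutation matrix $w$. By Theorem \ref{thm:norm}(2) and Proposition \ref{prop:iwahori},
\[
\res\big(\ev_{\cY_i}(R(Z)E)\,\varphi'\big)=0.
\]
The operators $T_j$ act on $\varphi'$ by scalars, which specialize $P(Z)$ to $(Z-1)R(Z)$. Since $\ev_{\cY_i}$ kills the multiples of $P(Z)$, we may set $Z=1$ in $E$. Then $B(X,1)$ specializes to $R(X)$, and we obtain
\[
R(Y)\,Y^2R(S_2/Y)\,\res(m_{\cY_i}\varphi')=0.
\]
The symbol $\res(m_{\cY_i}\varphi')$ lies in $\cW^U$. By Step 2, the only eigenvalue there of the operator on the left is $R(1)^2\neq0$. Hence
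\begin{equation}\label{eq:partial}
\lambda(m_{\cY_i}\varphi')=0\qquad(i=0,1,2).
\end{equation}

\emph{Step 4: Conclusion.} Divide the set $\cY$ of all index $q$ sublattices of $\Lambda_0$ into three parts: those not containing $e_3$, those containing $e_3$ but not $e_2$, and the one containing both. These parts have the form $w_i\cY_i$ for permutation matrices $w_0,w_1,w_2$. We have
\[
m_{w_i\cY_i}\varphi=w_i\big(m_{\cY_i}(w_i^{-1}\varphi)\big).
\]
So Lemma \ref{lem:detect} and \eqref{eq:partial} give $\lambda(m_\cY\varphi)=0$. On the other hand, the second identity of Lemma \ref{lem:cj} gives
\[
m_\cY\varphi=\big(R(1)+R(\beta)+R(\beta^{-1})\big)\varphi=R(1)\varphi.
\]
This contradicts $\lambda(\varphi)\neq0$.
\end{proof}

\subsection{Degeneracy maps and level raising}\label{sec:cors}
We now assume that $K_\ell=\GL_3(\Z_\ell)$, and all lattices lie in $\Q_\ell^3$. For $x\in\cH^{K_\ell}$ and $\Lambda=g\Z_\ell^3$, we write $x(\Lambda)=gx$. An \emph{edge} is a pair of lattices $\Lambda\supset\Lambda'$ of index $\ell$. The group $\GL_3(\Q_\ell)$ acts transitively on edges, and the component at $\ell$ of $K_0(\ell)$ is the stabilizer of one of them. So a class of level $K_0(\ell)$ is an equivariant function $y$ from edges to $\cH$.

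The sum of the three degeneracy maps is
\[
\iota(x_0,x_1,x_2)(\Lambda,\Lambda')=x_0(\Lambda)+x_1(\Lambda')+\sum_{\ell\Lambda\subsetneq\Lambda''\subsetneq\Lambda'}x_2(\Lambda'').
\]
The three trace maps are the transposed correspondences. Their values at a lattice $L$ are the sums of $y(\Lambda,\Lambda')$ over the edges with $\Lambda=L$, with $\Lambda'=L$, and with $\ell\Lambda\subsetneq L\subsetneq\Lambda'$, respectively. We write $\iota^\dagger y$ for the triple of traces.

\begin{proof}[Proof of Corollary \ref{cor:inj}]
Let $\omega:\cH\to\cH_{N,\psi}$ be the quotient map. The vectors $x$ with $\omega(gx)=0$ for all $g$ form a subrepresentation of $\cH$. By exactness of twisted coinvariants, it has no generic subrepresentation. If it were nonzero, it would contain an irreducible subrepresentation, because $\cH$ is admissible. So it is zero by Theorem \ref{thm:main}.

Suppose that $\iota(x_0,x_1,x_2)=0$. For $\mu\in\Z^3$, put
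\[
\Lambda_\mu=\bigoplus_j\ell^{\mu_j}\Z_\ell e_j,\qquad f_i(\mu)=\omega(x_i(\Lambda_\mu)),\qquad h(\mu)=\mu_1-\mu_3.
\]
Every lattice is an $N$-translate of some $\Lambda_\mu$, so it suffices to show that all $f_i(\mu)$ vanish. If $h(\mu)<0$, then $\psi$ is nontrivial on the stabilizer of $\Lambda_\mu$ in $N$, and $f_i(\mu)=0$. We proceed by induction on $h(\mu)$. Let $\varepsilon_1,\varepsilon_2,\varepsilon_3$ be the standard basis of $\Z^3$.

First consider the edge $(\Lambda_{\mu-\varepsilon_1-\varepsilon_2},\Lambda_{\mu-\varepsilon_1})$. One of the lattices $\Lambda''$ is $\Lambda_{\mu-\varepsilon_1+\varepsilon_3}$. The other $\ell$ are translates of $\Lambda_\mu$ by the $(1,3)$ root subgroup, on which $\psi$ is trivial. Hence
\[
f_0(\mu-\varepsilon_1-\varepsilon_2)+f_1(\mu-\varepsilon_1)+f_2(\mu-\varepsilon_1+\varepsilon_3)+\ell f_2(\mu)=0.
\]
The first three terms vanish by induction. So $f_2$ vanishes at every weight of height $h(\mu)$.

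Next consider the edges $(\Lambda_\mu,\Lambda_{\mu+\varepsilon_3})$ and $(\Lambda_{\mu-\varepsilon_1},\Lambda_\mu)$. For both, each $\Lambda''$ is an $N$-translate of some $\Lambda_\nu$ with $h(\nu)\leq h(\mu)$. We obtain $f_0(\mu)=-f_1(\mu+\varepsilon_3)=0$ and $f_1(\mu)=-f_0(\mu-\varepsilon_1)=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:raise}]
Choose a nonzero $x\in H^2(X_K,V)$ that is killed by $\fm$ and on which $T_{\ell,1},T_{\ell,2},T_{\ell,3}$ act by scalars $a,b,c$. By \cite{Sch}, applied with $\Sigma\setminus\{\ell\}$, the representation $\rho$ is unramified at $\ell$ and
\[
X^3-aX^2+\ell bX-\ell^3c=(X-\alpha_1)(X-\alpha_2)(X-\alpha_3).
\]
Put $s=\ell^2+\ell+1$ and $t=\ell+1$. Counting flags in $\F_\ell^3$ shows that $\iota^\dagger\iota$ acts on $(kx)^{\oplus3}$ by
\[
\begin{pmatrix}
s&a&tb\\
b/c&s&ta\\
ta/c&tb/c&\ell s+ab/c
\end{pmatrix}.
\]
For the last entry, note that $L$ itself is counted $st$ times. Each other lattice $L'$ with $[L:L\cap L']=[L':L\cap L']=\ell$ is counted once, and the sum over these lattices is the operator $T_{\ell,1}T_{\ell,2}T_{\ell,3}^{-1}-s$.

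The determinant of this matrix is
\[
\ell s^3+t^2\Big(\frac{a^3}{c}+\frac{b^3}{c^2}\Big)-\frac{a^2b^2}{c^2}-s(\ell^2+4\ell+1)\frac{ab}{c}
=\frac{1}{\ell^5c^2}\prod_{i\neq j}(\alpha_i-\ell\alpha_j),
\]
which is $0$ by hypothesis. So $\iota^\dagger\iota$ kills a nonzero triple $\mathbf x\in(kx)^{\oplus3}$. The class $\iota(\mathbf x)$ is $\ell$-new and killed by $\fm$, and it is nonzero by Corollary \ref{cor:inj}.
\end{proof}

\end{document}
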